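\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dB}{\dot B}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Id}{{\rm Id}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}[1]{\left\|#1\right\|}

\begin{document}
\title[Non-uniqueness on the plane and for large data]
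{Sharp non-uniqueness for the Navier--Stokes equations in critical spaces: the plane and large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mild solutions of the unforced Navier--Stokes equations are unique in $C([0,T);L^n(\R^n))$ when $n\geq3$. We prove that this fails for $n=2$: every divergence-free datum in $L^2(\R^2)$ generates infinitely many solutions in $C([0,\infty);L^2(\R^2))$. More precisely, uniqueness holds in $C([0,T);\dB^{2/p-1}_{p,q}(\R^2))$ if and only if $p\leq2$ and $q=1$. The proof rests on non-zero time-periodic flows of finite energy whose singular points follow a Weierstrass function. Time dependence is necessary, since we also show that the only stationary solution in $L^2(\R^2)$ is zero. For $n\geq3$, we remove the smallness of the data from Fujii's non-uniqueness theorem.
\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for an incompressible viscous fluid in $\R^n$, $n\geq2$:
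\begin{equation}\label{NS}
\begin{cases}
\partial_tu-\Delta u+\PP\div(u\otimes u)=0,\qquad&t>0,\ x\in\R^n,\\
\div u=0,&t\geq0,\ x\in\R^n,\\
u(0,x)=u_0(x),&x\in\R^n.
\end{cases}
\end{equation}
Here $u$ is the velocity, $u_0$ is a divergence-free datum, and $\PP$ is the Helmholtz projection.

For $n\geq3$, Fujii \cite{F1} classified the critical Besov spaces according to whether small mild solutions of \eqref{NS} are unique. His non-unique solutions start from small data and converge to non-zero solutions of
\begin{equation}\label{sNS}
-\Delta U+\PP\div(U\otimes U)=0,\qquad\div U=0.
\end{equation}
This paper extends his theorem to data of any size and to the plane. On the plane the threshold is different, and the energy space $L^2(\R^2)$ lies on the side of non-uniqueness.

\subsection{Known results}
Mild solutions are the solutions of
\begin{equation}\label{mild}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-\tau)\Delta}\PP\div(u\otimes u)(\tau)\,d\tau;
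\end{equation}
see Definition \ref{df:mild}. The spaces $L^n(\R^n)$ and $\dB^{n/p-1}_{p,q}(\R^n)$ are critical for the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$. For $n\geq3$, uniqueness in $C([0,T);L^n)$ is due to Furioli--Lemari\'e-Rieusset--Terraneo \cite{FLT}; see also Meyer \cite{Mey} and Lions--Masmoudi \cite{LM}. Its Besov version is the following.

\begin{prop}[{\cite[Proposition 1.1]{F1}}]\label{prop:known}
Let $n\geq3$. Suppose that $1\leq p<n$ and $1\leq q\leq\infty$, or that $p=n$ and $1\leq q\leq2$. Then mild solutions are unique in $C([0,T);\dB^{n/p-1}_{p,q}(\R^n))$, where for $q=\infty$ only small solutions are admitted.
\end{prop}

For $n\geq3$ and every other pair $(p,q)$, \cite[Theorem 1.2]{F1} gives infinitely many global solutions. There the datum must be small if $p<2n$ and $q<\infty$, and zero otherwise. On $\T^n$, Cheskidov--Hou \cite{CH} proved non-uniqueness in all Besov spaces of negative regularity; in the critical spaces with $n<p<\infty$ and $q<\infty$, their result holds locally in time for all data. For non-uniqueness of solutions which are smooth for $t>0$, see \cite{CP,CLY}. In the supercritical space $L^2$ in three dimensions, see Buckmaster--Vicol \cite{BV} and, for stationary solutions, Zhao \cite{Zhao}.

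For $n=2$, solutions are unique in $L^\infty_tL^2\cap L^2_t\dot H^1$. Uniqueness in $C_tL^2$ alone is sometimes quoted as known, but the proofs in \cite{FLT,LM} need $n\geq3$, and the question is recorded as open in \cite[Section 1]{CH}; see also \cite{Radu}. On $\T^2$, uniqueness holds in the Lorentz class $C_tL^{2,1}$ by Lemari\'e-Rieusset \cite{LR2}, and fails in $C_tL^p$ for $p<2$ by Cheskidov--Luo \cite{CL}. The non-zero stationary flows on $\T^2$ of \cite{LR2,ABGN,CH} are constructed in spaces larger than $L^2$. The closest result to ours is that of Fujii \cite{F2}: for each $q>1$, a suitable small \emph{external force} in $\dB^{-2}_{2,q}(\R^2)$ generates two stationary solutions in $\dB^0_{2,q}(\R^2)$.

\subsection{Main results}
Our first theorem needs neither a force nor a smallness condition.

\begin{thm}\label{thm:main}
Let $n\geq2$, and assume one of the following.
\begin{itemize}
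\item[\rm(N1)] $p=n$ and $2<q\leq\infty$,
\item[\rm(N2)] $n<p\leq\infty$ and $1\leq q\leq\infty$,
\item[\rm(N3)] $n=2$, $1\leq p\leq2$ and $1<q\leq\infty$.
\end{itemize}
Put $X=\dB^{n/p-1}_{p,q}(\R^n)$ and let $u_0\in X$ be divergence-free. If $q=\infty$, suppose also that $u_0\in\dB^{n/p-1}_{p,r}(\R^n)$ for some $r<\infty$. Then \eqref{NS} has global mild solutions $u_m\in C([0,\infty);X)$, $m\in\N$, no two of which agree on any interval $[0,T)$. Moreover, there are non-zero solutions $U_m\in C(\R;X)$ of the unforced equations such that
\[
\lim_{t\to\infty}\n{u_m(t)-U_m(t)}_X=0,\qquad\lim_{m\to\infty}\sup_{t\in\R}\n{U_m(t)}_X=0.
\]
Under {\rm(N1)} or {\rm(N2)}, one can take $U_m$ stationary. Under {\rm(N3)}, one can take $U_m\in C(\R;L^2(\R^2))$ periodic in time and $u_m\in L^2_{\rm loc}([0,\infty)\times\R^2)$.
\end{thm}

The second theorem shows that the range (N3) is optimal, and that its periodic flows in $L^2$ cannot be stationary.

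\begin{thm}\label{thm:rigid}
Let $n=2$.
\begin{itemize}
\item[\rm(i)] For $1\leq p\leq2$, mild solutions of \eqref{NS} are unique in $C([0,T);\dB^{2/p-1}_{p,1}(\R^2))$.
\item[\rm(ii)] If $U\in L^2(\R^2)$ solves \eqref{sNS}, then $U=0$.
\end{itemize}
\end{thm}

\begin{rem}
We comment on the scope of these statements.
\begin{enumerate}
\item The case $p=q=2$ of (N3) says that every divergence-free $u_0\in L^2(\R^2)$, including $u_0=0$, has infinitely many solutions in $C([0,\infty);L^2(\R^2))$. They are ordinary distributional solutions, with $u\otimes u\in C_tL^1$. They do not belong to $L^2_t\dot H^1$.
\item For $n=2$ the classification is complete: uniqueness holds exactly when $p\leq2$ and $q=1$. With Proposition \ref{prop:known}, we obtain a dichotomy for all $n\geq2$, $1\leq p\leq\infty$ and $1\leq q<\infty$. Either every datum has at most one solution, or every datum has infinitely many global ones.
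\item Since $\dB^1_{1,q}(\R^2)\hookrightarrow L^{2,q}(\R^2)$, uniqueness fails in $C_tL^{2,q}$ for every $q>1$. The Franke and Jawerth embeddings $\dB^1_{1,p}\hookrightarrow\dot F^{2/p-1}_{p,q}$ $(1<p<\infty)$ and $\dot F^1_{1,q}\hookrightarrow\dB^0_{2,1}$ show that, for $p<\infty$, uniqueness holds in $C_t\dot F^{2/p-1}_{p,q}(\R^2)$ exactly when $p=1$.
\item Under (N1) and (N2), as in \cite{F1}, solutions need not be locally square integrable. We define the nonlinear term by mollification and require the same limit for every mollifier. We do not claim the absolute convergence of paraproducts used in \cite{CH}.
\item Two questions for $q=\infty$ are not settled here: the data excluded from Theorem \ref{thm:main}, and the need for smallness in Proposition \ref{prop:known}.
\end{enumerate}
\end{rem}

\subsection{Outline of the proof}
The main task is to construct the periodic flow. Let $E=\operatorname{diag}(1,-1)$, and let $\Phi$ be the Stokes flow driven by a point stress $E\delta_{y(t)}$. It has size $1/r$, where $r=|x-y(t)|$. We look for $U\approx a\Phi$, where $a$ varies slowly with $\log r$. Seen from distance $r$, the part of $U\otimes U$ inside the disc of radius $r$ acts as a point stress. So no force is needed if the trace-free part of its integral equals $aE$. This leads to
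\[
r\partial_ra=c\,a^2,\qquad\text{that is,}\qquad a=\frac1{\eps^{-1}+c\log(1/r)},
\]
where $c$ is the integral of $\frac12(\Phi_1^2-\Phi_2^2)$ per unit of $\log r$. If $c>0$, then $a\Phi$ is square integrable near $y(t)$.

For a point at rest, $c=0$, and this cancellation is the source of Theorem \ref{thm:rigid} (ii). We break it by shaking the point in the $x_1$ direction, with amplitude comparable to $r$ on the time scale $r^2$, for all small $r$ at once. This damps the Fourier modes of $\Phi$ unequally and makes $c$ positive. We use four symmetric points, so that their far fields cancel, and obtain an exact solution from the Schauder--Tychonoff theorem.

A logarithmic profile of this type underlies the non-uniqueness of Ni--Sacks \cite{NiS} and Terraneo \cite{Ter} for a critical heat equation. Dyadic amplitudes of size $1/|j|$, and the use of the square's symmetries to make the total stress scalar, appear in the forced construction of \cite{F2}. Singularities moving along H\"older curves were studied in \cite{KZ,FOY}. What is new here is the use of rough motion to make the singularity sustain itself.

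For (N1) and (N2), we use a time-dependent variant of the scheme of \cite{F1}. From it we take the operator $\mathcal D$, the use of Nash's lemma, and the spreading of each correction over many frequencies. We observe that the stress to be cancelled need not be small. The iteration can therefore start from $e^{t\Delta}u_0$, and no well-posedness theory is needed.

\subsection{Organization of the paper}
Section \ref{sec:pre} contains the definitions and bilinear estimates. Section \ref{sec:stokes} studies moving stresses, and Section \ref{sec:per} constructs the periodic flows. Section \ref{sec:osc} gives the construction for (N1) and (N2). Theorems \ref{thm:main} and \ref{thm:rigid} are proved in Sections \ref{sec:pf} and \ref{sec:rigid}.

\section{Preliminaries}\label{sec:pre}

The letters $c,C$ stand for positive constants whose values may change. We write $M^\circ$ for the trace-free part of a matrix $M$, and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. With the homogeneous Littlewood--Paley blocks $\Delta_j$, the Besov and Chemin--Lerner norms are
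\[
\n f_{\dB^s_{p,q}}=\big\|\{2^{sj}\n{\Delta_jf}_{L^p}\}_j\big\|_{\ell^q(\Z)},\qquad
\n f_{\widetilde{L^\theta}(I;\dB^s_{p,q})}=\big\|\{2^{sj}\n{\Delta_jf}_{L^\theta(I;L^p)}\}_j\big\|_{\ell^q(\Z)}.
\]
We only use $s<n/p$, and we realize these spaces in $\mathscr S'$ by requiring $f=\sum_j\Delta_jf$. We refer to \cite[Chapter 2]{BCD} for Bernstein's inequality, Bony's decomposition, and the bound $\n{e^{t\Delta}\Delta_jf}_{L^p}\leq Ce^{-c4^jt}\n{\Delta_jf}_{L^p}$.

For $\phi\in\mathscr S$, the matrix $\nabla\PP\phi$ is trace-free, and it lies in $L^1\cap L^\infty$ together with all its derivatives. Thus $\langle\PP\div F,\phi\rangle:=-\int F:\nabla\PP\phi\,dx$ is defined for $F\in L^1+L^\infty$.

\begin{df}\label{df:mild}
For $f\in\dB^{-1}_{\infty,\infty}$ and $\chi\in\mathscr S$ with $\int\chi=1$, put $f_\delta=\delta^{-n}\chi(\cdot/\delta)*f\in L^\infty$. We set
\[
\PP\div(f\otimes f):=\lim_{\delta\to0}\PP\div(f_\delta\otimes f_\delta)\quad\text{in }\mathscr S',
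\]
provided that the limit exists for every $\chi$ and does not depend on $\chi$. A divergence-free $u\in C([0,T);\dB^{n/p-1}_{p,q})$ is a \emph{mild solution} if this term is defined at almost every time and \eqref{mild} holds when tested with any $\phi\in\mathscr S$, with an absolutely convergent time integral.
\end{df}

For $f\in L^2+L^\infty$, this is the term given by the pointwise product. Only that case occurs in Proposition \ref{prop:known}, in Theorem \ref{thm:rigid}, and in our solutions for (N3).

In the rest of this section $n=2$. Fix $4\leq\theta<\infty$ and put $\sigma=2/\theta$. For $I=(t_0,t_1)$, let
\[
Y_{p,q}(I)=\widetilde{L^\infty}(I;\dB^{2/p-1}_{p,q}),\qquad Z_{p,q}(I)=\widetilde{L^\theta}(I;\dB^{2/p-1+\sigma}_{p,q}),
\]
\[
\cB(v,w)(t)=-\frac12\int_{t_0}^te^{(t-\tau)\Delta}\PP\div(v\otimes w+w\otimes v)(\tau)\,d\tau .
\]
These spaces increase with $p$ and $q$, and $Z_{2,\theta}(I)=L^\theta(I;\dB^\sigma_{2,\theta})$. Separating high and low frequencies gives
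\begin{equation}\label{Zemb}
Z_{2,\infty}(I)\subset L^\theta(I;L^b+L^\infty)\qquad\text{for }2\leq b<2/(1-\sigma).
\end{equation}

\begin{lemm}\label{lem:bil}
Let $1\leq p\leq2$ and $1\leq q\leq\infty$. With $C$ independent of $I$,
\begin{align*}
\n{\cB(v,w)}_{Y_{p,q}\cap Z_{p,q}}&\leq C\n v_{Y_{p,\infty}}\n w_{Z_{p,q}},\\
\n{\cB(v,w)}_{Y_{p,q}\cap Z_{p,q}}&\leq C\big(\n v_{Z_{2,\infty}}\n w_{Z_{p,q}}+\n v_{Z_{p,q}}\n w_{Z_{2,\infty}}\big).
\end{align*}
If $q<\infty$ and either right-hand side is finite, then $\cB(v,w)\in C(\overline I;\dB^{2/p-1}_{p,q})$. If moreover $t_1=\infty$, it tends to zero in this space as $t\to\infty$.
\end{lemm}

\begin{proof}
Put $s=2/p-1$ and $w_k=2^{(s+\sigma)k}\n{\Delta_kw}_{L^\theta L^p}$, and define $v_k$ likewise. In the two paraproducts of Bony's decomposition, estimate the low frequency factor in $L^\infty_x$ and the other in $L^p_x$. In the remainder, use
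\[
\n{\Delta_j(\Delta_{k'}v\otimes\Delta_kw)}_{L^p}\leq C2^{(1-s)j}\n{\Delta_{k'}v}_{L^{p'}}\n{\Delta_kw}_{L^p},\qquad
\n{\Delta_{k'}v}_{L^{p'}}\leq C2^{sk'}\n{\Delta_{k'}v}_{L^2}.
\]
Since $0<\sigma\leq1-\sigma$, we obtain
\begin{align*}
\n{\Delta_j(v\otimes w)}_{L^\theta L^p}&\leq C2^{(1-s-\sigma)j}\sum_k2^{-\sigma|j-k|}\n v_{Y_{p,\infty}}w_k,\\
\n{\Delta_j(v\otimes w)}_{L^{\theta/2}L^p}&\leq C2^{(1-s-2\sigma)j}\sum_k2^{-\sigma|j-k|}\big(\n v_{Z_{2,\infty}}w_k+\n w_{Z_{2,\infty}}v_k\big).
\end{align*}
Young's inequality in time, with the kernel $2^je^{-c4^jt}$, gives both estimates. Each $\Delta_j\cB(v,w)$ is continuous in $L^p$, and it vanishes at $t=\infty$ because $\theta<\infty$. The last assertions follow by dominated convergence in $j$.
\end{proof}

We also need two standard product laws on $\R^2$, which follow from the same decomposition:
\begin{equation}\label{prod}
\n{fg}_{L^2}\leq C\n f_{\dB^\sigma_{2,\infty}}\n g_{\dot H^{1-\sigma}},\qquad
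\n{fg}_{\dB^{-1}_{2,\infty}}\leq C\n f_{\dB^0_{2,1}}\n g_{\dB^0_{2,\infty}}.
\end{equation}

\section{Stokes flows driven by moving stresses}\label{sec:stokes}

In this section and the next, $n=2$. Let $K(\tau,x)$ be the kernel of $-e^{\tau\Delta}\PP\div$. It maps matrices to vectors and $K(\tau,x)\Id=0$. The Oseen kernel bounds \cite[Chapter 11]{LR1} and $\partial_\tau K=\Delta K$ give
\begin{equation}\label{K}
|\partial_\tau^k\nabla^mK(\tau,x)|\leq C_{k,m}(\sqrt\tau+|x|)^{-3-2k-m},\qquad\tau>0.
\end{equation}
For a matrix field $f$, define
\[
\cS f(t,x)=\int_{-\infty}^t\int_{\R^2}K(t-s,x-z)f(s,z)\,dz\,ds .
\]
For $P=(t,x)$ and $P'=(t',x')$, write $|P-P'|_*=|t-t'|^{1/2}+|x-x'|$.

\begin{lemm}\label{lem:atom}
Let $y:\R\to\R^2$ satisfy
\begin{equation}\label{path}
|y(t)-y(s)|\leq\tfrac12|t-s|^{1/2},
\end{equation}
and put $r(P)=|x-y(t)|$. Let $d>0$, let $|f|\leq d^{-2}\mathbf 1_{\{r\leq d\}}$, and put $\mu(s)=\int f(s,z)\,dz$. Then the integral $\cS f$ converges absolutely and, with an absolute constant $C$,
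\begin{gather}
|\cS f(P)|\leq C(d+r(P))^{-1},\label{A1}\\
|\cS f(P)-\cS f(P')|\leq C|P-P'|_*^{1/2}\big(d+\min\{r(P),r(P')\}\big)^{-3/2},\label{A2}\\
\Big|\cS f(P)-\int_{-\infty}^tK(t-s,x-y(s))\mu(s)\,ds\Big|\leq\frac{Cd}{r(P)^2}\qquad\text{if }r(P)\geq d.\label{A3}
\end{gather}
Estimates \eqref{A1} and \eqref{A2} also hold with $d=0$ for $f(s)=\mu(s)\delta_{y(s)}$, $|\mu|\leq1$.
\end{lemm}

\begin{proof}
Write $r=r(P)$ and $\tau=t-s$. We claim that, for $\beta\in\{0,1/2\}$,
\begin{equation}\label{Ib}
\int_{-\infty}^t\int(\sqrt\tau+|x-z|)^{-3-\beta}|f(s,z)|\,dz\,ds\leq C(d+r)^{-1-\beta}.
\end{equation}
If $r\geq2d$ and $|z-y(s)|\leq d$, then \eqref{path} gives
\begin{equation}\label{sep}
\sqrt\tau+|x-z|\geq\tfrac12(\sqrt\tau+r).
\end{equation}
In this case the integral is at most $C\int_0^\infty(\sqrt\tau+r)^{-3-\beta}d\tau$. If $r<2d$, it is at most
\[
Cd^{-2}\int_0^{d^2}\tau^{-(1+\beta)/2}d\tau+C\int_{d^2}^\infty\tau^{-(3+\beta)/2}d\tau .
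\]
This proves \eqref{Ib}, and hence \eqref{A1}.

For \eqref{A2}, let $t'\leq t$ and $\eta=|P-P'|_*$. By \eqref{A1} we may assume $\eta\leq d+\min\{r(P),r(P')\}$. For $s<t'$, \eqref{K} bounds the difference of the two kernels by
\[
C\eta^{1/2}\big[(\sqrt{t-s}+|x-z|)^{-7/2}+(\sqrt{t'-s}+|x'-z|)^{-7/2}\big],
\]
and \eqref{Ib} applies. The times $t'<s<t$ contribute at most $C\eta^2r^{-3}$ if $r\geq2d$, and at most $C\eta d^{-2}$ otherwise. This proves \eqref{A2}. For a point mass, only the case $r\geq2d$ occurs and the proofs are the same.

For $r\geq2d$, the mean value theorem and \eqref{sep} bound the left side of \eqref{A3} by $Cd\int_0^\infty(\sqrt\tau+r)^{-4}d\tau$. For $d\leq r<2d$, apply \eqref{A1} to each of its two terms.
\end{proof}

We now choose the motion. The Weierstrass function
\[
\gamma(t)=\sum_{k=0}^\infty2^{-k}\cos(4^kt)
\]
is $2\pi$-periodic, with $|\gamma|\leq2$ and $|\gamma(t)-\gamma(s)|\leq C|t-s|^{1/2}$. Let $J$ be the rotation by $\pi/2$, and recall that $E=\operatorname{diag}(1,-1)$. For $i=0,1,2,3$, put
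\[
y_i(t)=(3+\kappa\gamma(t))J^ie_1,\qquad\Phi^{(i)}(t,x)=(-1)^i\int_{-\infty}^tK(t-s,x-y_i(s))E\,ds .
\]
Here $0<\kappa\leq1/4$ is small enough for \eqref{path} to hold. At each time the four points are more than $3$ apart. Define
\[
\Phi=\sum_{i=0}^3\Phi^{(i)},\qquad\rho(t,x)=\min_i|x-y_i(t)|,\qquad\Omega=\{\rho>0\},\qquad\omega(r)=\frac1{r(1+r)},
\]
and, for a function $g$ on $\Omega$,
\[
[g]=\sup_{P\neq P'}\frac{|g(P)-g(P')|}{|P-P'|_*^{1/2}}\min\{\rho(P),\rho(P'),1\}^{3/2}.
\]
Then
\begin{equation}\label{Phi}
|\Phi|\leq C\omega(\rho),\qquad[\Phi]\leq C.
\end{equation}
Indeed, Lemma \ref{lem:atom} gives $|\Phi|\leq C/\rho$ and $[\Phi]\leq C$. For $|x|\geq10$, we may subtract $K(t-s,x)$ from each kernel because $\sum_i(-1)^i=0$, and then \eqref{K} gives $|\Phi|\leq C|x|^{-2}$.

A vector field $g$ is called \emph{symmetric} if $g(t,Ox)=Og(t,x)$ for $O=J$ and $O=E$. The field $\Phi$ is symmetric, since $\cS$ commutes with orthogonal changes of variables and $JEJ^\top=-E$.

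The next proposition is where the roughness of $\gamma$ is used. For $v\in\R^2$, put $\cQ(v)=\frac12(v_1^2-v_2^2)$.

\begin{prop}\label{prop:res}
If $\kappa$ is sufficiently small, there are $c_0,C>0$ such that
\[
\int_{r<|x-y_0(t)|<1}\cQ(\Phi(t,x))\,dx\geq2c_0\log\frac1r-C\qquad\text{for all }t\in\R,\ 0<r\leq1.
\]
\end{prop}

\begin{proof}
Fix $t$; no constant below depends on it. Put $f(z)=\Phi^{(0)}(t,y_0(t)+z)$. By Lemma \ref{lem:atom},
\begin{equation}\label{f}
|f(z)|\leq C|z|^{-1},\qquad|f(z)-f(z')|\leq C|z-z'|^{1/2}\min\{|z|,|z'|\}^{-3/2}.
\end{equation}
The other three fields $\Phi^{(i)}$ are bounded on the unit disc around $y_0(t)$, so they change the integral by $O(1)$. It suffices to estimate $\int_{r<|z|<1}\cQ(f)\,dz$.

\smallskip\noindent{\it Step 1. The Fourier transform.}
Write $\xi=\lambda(\cos\vartheta,\sin\vartheta)$ and $\gamma_\lambda(\tau)=\lambda(\gamma(t-\lambda^{-2}\tau)-\gamma(t))$, so that $|\gamma_\lambda(\tau)|\leq C|\tau|^{1/2}$. The projection of $E\xi$ onto $\xi^\perp$ is $-\lambda\sin2\vartheta\,(-\sin\vartheta,\cos\vartheta)$. Hence
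\[
\widehat f(\xi)=\frac{i\sin2\vartheta}\lambda\,G(\xi)\,(-\sin\vartheta,\cos\vartheta),\qquad
G(\xi)=\int_0^\infty e^{-\tau}e^{-i\kappa\gamma_\lambda(\tau)\cos\vartheta}\,d\tau .
\]
Let $m_\lambda$ and $\nu_\lambda$ be the mean and the variance of $\gamma_\lambda$ for the probability measure $e^{-\tau}d\tau$ on $(0,\infty)$. Both are bounded uniformly in $\lambda$. Expanding the cosine gives, uniformly in $\xi$,
\begin{align*}
|G|^2&=\int_0^\infty\!\!\int_0^\infty e^{-\tau-\tau'}\cos\big(\kappa(\gamma_\lambda(\tau)-\gamma_\lambda(\tau'))\cos\vartheta\big)\,d\tau\,d\tau'\\
&=1-\kappa^2\nu_\lambda\cos^2\vartheta+O(\kappa^4).
\end{align*}
Since $\int_0^{2\pi}\cos2\vartheta\sin^22\vartheta\,d\vartheta=0$ and $\int_0^{2\pi}\cos2\vartheta\sin^22\vartheta\cos^2\vartheta\,d\vartheta=\pi/8$, we obtain
\begin{equation}\label{ang}
\lambda^2\int_0^{2\pi}\big(|\widehat f_1|^2-|\widehat f_2|^2\big)\,d\vartheta
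=-\int_0^{2\pi}\cos2\vartheta\sin^22\vartheta\,|G|^2\,d\vartheta=\frac\pi8\kappa^2\nu_\lambda+O(\kappa^4).
\end{equation}

\smallskip\noindent{\it Step 2. A lower bound for the variance.}
Let $\lambda\geq1$. Choose $k\geq0$ with $2^k\leq\lambda<2^{k+1}$, and put $\beta=4^k\lambda^{-2}\in(1/4,1]$. Fix $h\in\mathscr S(\R)$ with $\supp\widehat h\subset(1/2,2)$ and $\widehat h(1)=1$. For any $L\geq1$, only the $k$th term of $\gamma$ contributes to the following integral:
\[
\Big|\int_\R(\gamma_\lambda(\tau)-m_\lambda)\,\beta h(\beta(\tau-L))\,d\tau\Big|=\frac{\lambda2^{-k}}2\geq\frac12 .
\]
The region $|\tau-L|>L$ contributes at most $CL^{-1/2}$. Fixing $L$ large, we get $\int_0^{2L}|\gamma_\lambda-m_\lambda|\,d\tau\geq c$, and so $\nu_\lambda\geq c$ by the Cauchy--Schwarz inequality. We now fix $\kappa$ so small that \eqref{ang} is bounded below by a positive constant for all $\lambda\geq1$.

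\smallskip\noindent{\it Step 3. Return to physical space.}
Put $f^r=(e^{r^2\Delta}-e^\Delta)f$. By Plancherel's theorem, \eqref{ang} and Step 2,
\[
\int_{\R^2}\cQ(f^r)\,dz\geq c\int_1^\infty\big(e^{-r^2\lambda^2}-e^{-\lambda^2}\big)^2\frac{d\lambda}\lambda-C\geq c\log\frac1r-C.
\]
From \eqref{f} we have
\[
\big|e^{r^2\Delta}f(z)-f(z)\mathbf 1_{\{|z|>r\}}\big|\leq Cr^{1/2}(r+|z|)^{-3/2}.
\]
For $|z|\leq2r$ this uses only the first bound in \eqref{f}. For $|z|>2r$, use the second bound within distance $|z|/2$ of $z$, and the Gaussian decay elsewhere. The right side has $L^2$ norm independent of $r$, so $\n{f^r-f\mathbf 1_{\{r<|z|<1\}}}_{L^2}\leq C$. Also $\n{f\mathbf 1_{\{r<|z|<1\}}}_{L^2}^2\leq C\log(1/r)$. Therefore
\[
\int_{r<|z|<1}\cQ(f)\,dz\geq c\log\frac1r-C\Big(\log\frac1r\Big)^{1/2}-C,
\]
and the proposition follows.
\end{proof}

\section{Time-periodic flows on the plane}\label{sec:per}

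We keep $\kappa$ fixed as in Proposition \ref{prop:res}. This section proves the following theorem.

\begin{thm}\label{thm:per}
For every sufficiently small $\eps>0$, there is a $2\pi$-periodic divergence-free field $U\in C(\R;L^2(\R^2))$ which is a mild solution of the unforced equations from every initial time, and has the following properties.
\begin{itemize}
\item[\rm(i)] $C^{-1}\eps\leq\n{U(t)}_{L^2}^2\leq C\eps$ for all $t$.
\item[\rm(ii)] $U$ is continuous on $\Omega$. For all $t$, $i$ and $b>2$, $U(t)$ is not in $L^b$ on any neighborhood of $y_i(t)$.
\item[\rm(iii)] For $1<q\leq\infty$, $U\in C(\R;\dB^1_{1,q})$ and $\n U_{Y_{1,q}(\R)}\leq C_q\eps^{1-1/q}$.
\end{itemize}
\end{thm}

\subsection{Notation and key lemmas}
For $0<\eps\leq1/2$, put $\ell(r)=\eps^{-1}+\log_+(1/r)$. The function $\ell^{-2}\omega$ is non-increasing, and
\begin{equation}\label{ell}
1\leq\frac{\ell(r)}{\ell(d)}\leq1+\log\frac dr\quad(r\leq d),\qquad\sum_{k\geq0}\ell(2^{-k}r)^{-2}\leq\frac C{\ell(r)}\quad(r\leq1).
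\end{equation}
By \eqref{Phi} and Proposition \ref{prop:res}, we can fix $\delta\in(0,1)$ such that $|g-\Phi|\leq\delta\omega(\rho)$ implies
\begin{equation}\label{pos}
c_0\log\frac1r-C\leq\int_{r<|x-y_0(t)|<1}\cQ(g(t,x))\,dx\leq C\log\frac1r,\qquad0<r\leq1.
\end{equation}
For $M\geq1+[\Phi]$, let $\mathscr C$ be the set of symmetric, $2\pi$-periodic fields $g\in C(\Omega;\R^2)$ with
\[
|g-\Phi|\leq\delta\omega(\rho),\qquad[g]\leq M.
\]
It is convex and contains $\Phi$. By the Arzel\`a--Ascoli theorem it is compact for locally uniform convergence. \emph{The constants below are independent of $\eps$, $M$ and $g$.}

For $g\in\mathscr C$, define an amplitude and a velocity by
\begin{equation}\label{a}
\frac1{a(t,r)}=\frac1\eps+\int_{r<|x-y_0(t)|<1}\cQ(g(t,x))\,dx,\qquad v(P)=a(P)g(P),
\end{equation}
where $a(P)$ means $a(t,\rho(t,x))$. In particular $a(t,r)=\eps$ for $r\geq1$. For small $\eps$, \eqref{pos} gives
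\begin{equation}\label{av}
C^{-1}\ell(r)^{-1}\leq a(t,r)\leq C\ell(r)^{-1},\qquad|v|\leq C\ell(\rho)^{-1}\omega(\rho).
\end{equation}

\begin{lemm}\label{lem:a}
For $0<r,r'\leq1$ and $s,t\in\R$,
\begin{gather}
\int_{|x-y_i(t)|<r}(v\otimes v)^\circ(t,x)\,dx=(-1)^ia(t,r)E,\label{mass}\\
\Big|\frac1{a(t,r)}-\frac1{a(s,r)}\Big|\leq CM\frac{|t-s|^{1/4}}{r^{1/2}},\qquad
\Big|\frac1{a(t,r)}-\frac1{a(t,r')}\Big|\leq C\Big|\log\frac r{r'}\Big|.\label{aH}
\end{gather}
The integral of $(v\otimes v)^\circ(t)$ over any $J$-invariant set is zero.
\end{lemm}

\begin{proof}
Differentiating \eqref{a} gives
\[
\partial_ra=a^2\int_{|x-y_0(t)|=r}\cQ(g)\,dS=\int_{|x-y_0(t)|=r}\cQ(v)\,dS .
\]
Since $a(t,0+)=0$, the integral of $\cQ(v)$ over the disc of radius $r$ is $a(t,r)$. The off-diagonal entry $v_1v_2$ is odd in $x_2$. This proves \eqref{mass} for $i=0$. The other cases and the last assertion follow from $(v\otimes v)^\circ(t,Jx)=-(v\otimes v)^\circ(t,x)$.

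For $0<|z|<1$, the bounds $[g]\leq M$ and \eqref{path} imply
\[
\big|\cQ(g(t,y_0(t)+z))-\cQ(g(s,y_0(s)+z))\big|\leq CM|t-s|^{1/4}|z|^{-5/2}.
\]
Integration over $r<|z|<1$ gives the first bound in \eqref{aH}. The second follows from $|\cQ(g)|\leq C\rho^{-2}$.
\end{proof}

\begin{lemm}\label{lem:V}
Let $V=\cS(v\otimes v)$. For $P,P'\in\Omega$ and $r_*=\min\{\rho(P),\rho(P'),1\}$,
\begin{align}
|V(P)-a(P)\Phi(P)|&\leq CM\ell(\rho(P))^{-2}\omega(\rho(P)),\label{V1}\\
|V(P)-V(P')|&\leq C|P-P'|_*^{1/2}r_*^{-3/2}\ell(r_*)^{-1}.\label{V2}
\end{align}
\end{lemm}

\begin{proof}
Fix $P=(t,x)$. Put $r=\rho(P)$, $r_i=|x-y_i(t)|$ and $\bar r_i=\min\{r_i,1\}$. We split $v\otimes v$ into pieces to which Lemma \ref{lem:atom} applies.

\smallskip\noindent{\it Step 1. The exterior region.}
For $k\geq1$, the restriction of $v\otimes v$ to $\{2^{k-1}\leq\rho<2^k\}$ is $C\eps^24^{-k}$ times a function as in Lemma \ref{lem:atom}, with $y\equiv0$ and $d=2^{k+2}$. By Lemma \ref{lem:a} its spatial integral is a scalar matrix, which $K$ annihilates. We use \eqref{A3} if $|x|\geq d$, and \eqref{A1} otherwise. The total contribution of these pieces to $V(P)$ is at most
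\[
C\eps^2\sum_{k\geq1}2^{-k}(2^k+|x|)^{-2}\leq C\eps^2(1+r)^{-2}\leq C\ell(r)^{-2}\omega(r).
\]

\smallskip\noindent{\it Step 2. The four discs.}
Divide the unit disc around $y_i(s)$ by the annuli $d/2\leq|z-y_i(s)|<d$, where $d\in2^\Z\bar r_i$ and $d<2$. By \eqref{av}, each piece is $C\ell(d)^{-2}$ times a function as in Lemma \ref{lem:atom}. For $d\leq\bar r_i$ we use \eqref{A3}. The pieces with $d>\bar r_i$ occur only if $r_i<1$, and we treat them as errors by \eqref{A1}. By \eqref{ell}, the errors add up to at most
\[
C\sum_{d\leq\bar r_i}\ell(d)^{-2}d\,r_i^{-2}+C\sum_{\bar r_i<d<2}\ell(d)^{-2}d^{-1}\leq C\ell(r_i)^{-2}\omega(r_i)\leq C\ell(r)^{-2}\omega(r).
\]
We sum the main terms with \eqref{mass} and obtain
\begin{equation}\label{main}
V(P)=\sum_{i=0}^3(-1)^i\int_{-\infty}^ta(s,r_i)K(t-s,x-y_i(s))E\,ds+O\big(\ell(r)^{-2}\omega(r)\big).
\end{equation}

\smallskip\noindent{\it Step 3. Freezing the amplitude.}
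If $r\geq1$, the sum in \eqref{main} is $\eps\Phi(P)=a(P)\Phi(P)$. Let $r<1$, and assume by symmetry that $r=r_0$. By \eqref{av}, \eqref{aH} and \eqref{sep}, replacing $a(s,r)$ by $a(t,r)$ in the term $i=0$ costs at most
\[
CM\ell(r)^{-2}r^{-1/2}\int_0^\infty\tau^{1/4}(\sqrt\tau+r)^{-3}d\tau\leq CM\ell(r)^{-2}r^{-1}.
\]
The other terms equal $\eps\Phi^{(i)}(P)$, with $|\Phi^{(i)}(P)|\leq C$. In them we may replace $\eps$ by $a(t,r)$, because
\[
|\eps-a(t,r)|\leq C\eps\ell(r)^{-1}\log\frac1r\leq C\ell(r)^{-2}\Big(1+\log\frac1r\Big)^2\leq C\ell(r)^{-2}r^{-1}.
\]
This proves \eqref{V1}.

\smallskip\noindent{\it Step 4. The H\"older bound.}
Apply \eqref{A2} to the exterior pieces and to the annuli with $d=2^{-k}$, $k\geq0$. This gives
\[
|V(P)-V(P')|\leq C|P-P'|_*^{1/2}\Big(\eps^2+\sum_{k\geq0}\ell(2^{-k})^{-2}(2^{-k}+r_*)^{-3/2}\Big),
\]
and \eqref{V2} follows from \eqref{ell}.
\end{proof}

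\subsection{Proof of Theorem \ref{thm:per}}
We first find the solution and then estimate its norms.

\smallskip\noindent{\it Step 1. The fixed point.}
For $g\in\mathscr C$, define $\mathcal Tg(P)=V(P)/a(P)$. This field is symmetric and $2\pi$-periodic. From \eqref{av} and \eqref{V1},
\[
|\mathcal Tg-\Phi|\leq C_1M\eps\,\omega(\rho).
\]
Suppose that $M\eps\leq1$, so that $|V|\leq C\eps\omega(\rho)$. Let $\rho(P)\leq\rho(P')$. Since $|\rho(P)-\rho(P')|\leq|P-P'|_*$, \eqref{aH} gives
\[
\Big|\frac1{a(P)}-\frac1{a(P')}\Big|\leq CM|P-P'|_*^{1/2}r_*^{-1/2}.
\]
We insert this and \eqref{V2} into
\[
\mathcal Tg(P)-\mathcal Tg(P')=\frac{V(P)-V(P')}{a(P)}+V(P')\Big(\frac1{a(P)}-\frac1{a(P')}\Big).
\]
The result is $[\mathcal Tg]\leq C+CM\eps\leq C_2$. Fix $M=\max\{C_2,1+[\Phi]\}$. Then $\mathcal T$ maps $\mathscr C$ into itself for all small $\eps$.

If $g_k\to g$ in $\mathscr C$, the amplitudes and velocities converge pointwise. By \eqref{av} and the absolute convergence in Lemma \ref{lem:atom}, dominated convergence gives $\mathcal Tg_k\to\mathcal Tg$ pointwise on $\Omega$. The convergence is locally uniform by equicontinuity. Thus $\mathcal T$ is continuous, and it has a fixed point $g$ by the Schauder--Tychonoff theorem. The field $U=ag$ satisfies $U=\cS(U\otimes U)$ on $\Omega$.

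By \eqref{av}, $\n{U(t)}_{L^2}^2\leq C\eps$. Hence
\begin{equation}\label{Ueq}
U(t)=-\int_{-\infty}^te^{(t-s)\Delta}\PP\div F(s)\,ds,\qquad F=(U\otimes U)^\circ\in L^\infty(\R;L^1),
\end{equation}
where the integral converges absolutely in $L^1+L^\infty$. So $U(t)$ is divergence-free on all of $\R^2$, and the semigroup property gives \eqref{mild} from every initial time. By \eqref{mass},
\[
\int_{|x-y_i(t)|<r}|U(t,x)|^2dx\geq2a(t,r)\geq\frac c{\ell(r)},\qquad0<r\leq1.
\]
Taking $r=1$ completes (i). If $U(t)$ were in $L^b$ near $y_i(t)$ with $b>2$, the left side would decay like a power of $r$. This proves (ii).

\smallskip\noindent{\it Step 2. Besov estimates.}
By \eqref{Ueq}, $2^j\n{\Delta_jU(t)}_{L^1}\leq C\sup_s\n{\Delta_jF(s)}_{L^1}$ and $\Delta_jU\in C(\R;L^1)$. We fix $s$ and omit it. We claim that
\begin{equation}\label{mod}
\n{F(\cdot+h)-F}_{L^1}\leq C\ell(|h|)^{-1}.
\end{equation}
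For $|h|\geq1/4$ this follows from $\n F_{L^1}\leq C\eps$. Let $|h|<1/4$. The region $\rho<2|h|$ contributes at most $2\int_{\rho<3|h|}|F|\,dx\leq C\ell(|h|)^{-1}$. On $\rho\geq2|h|$, we bound $|U(x+h)-U(x)|$ by the geometric mean of the bounds from \eqref{av} and \eqref{V2}. This yields
\[
|F(x+h)-F(x)|\leq C|h|^{1/4}\min\{\rho,1\}^{-3/4}\ell(\rho)^{-2}\omega(\rho)^{3/2}.
\]
By \eqref{ell}, the integral of the right side over $\rho\geq2|h|$ is at most $C\ell(|h|)^{-2}$. This proves \eqref{mod}.

The kernel of $\Delta_j$ has mean zero, so \eqref{mod} and \eqref{ell} give $\n{\Delta_jF}_{L^1}\leq C\ell(2^{-j})^{-1}$. Moreover $\int F\,dx=0$ by Lemma \ref{lem:a}, and $\int|x||F|\,dx\leq C\eps$ by \eqref{av}. Hence also $\n{\Delta_jF}_{L^1}\leq C\eps2^j$. Altogether,
\[
\sup_t2^j\n{\Delta_jU(t)}_{L^1}\leq
\begin{cases}C(\eps^{-1}+j)^{-1},&j\geq0,\\ C\eps2^j,&j<0.\end{cases}
\]
This proves (iii). Continuity in $L^2$ follows from $\dB^1_{1,2}\hookrightarrow L^2$. \qed

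\section{Oscillating flows with large data}\label{sec:osc}

In this section $n\geq2$, and $(p,q)$ satisfies (N1) or (N2) with $q<\infty$. Put $s=n/p-1\in[-1,0]$ and $X=\dB^s_{p,q}(\R^n)$. Following \cite{F1}, let
\[
\mathcal D\psi=-\nabla\psi-(\nabla\psi)^\top+2(\div\psi)\Id .
\]
Then $\div\mathcal D\psi=-\Delta\psi+\nabla\div\psi$ is divergence-free.

\begin{prop}\label{prop:osc}
Let $u_0\in X$ be divergence-free, let $V=\div\mathcal D\psi$ with $\psi\in C_c^\infty(\R^n;\R^n)$, and let $\eps>0$. Then \eqref{NS} has a mild solution $u\in C([0,\infty];X)$ such that $u(\infty)$ solves \eqref{sNS} and
\[
\n{u(t)-e^{t\Delta}u_0-(1-e^{-t})V}_X\leq\eps\min\{t,1\},\qquad0\leq t\leq\infty .
\]
\end{prop}

We use Nash's lemma (\cite{Nash}; see \cite[Section 4.1]{F1}). It provides $r_0>0$, a finite set $\mathcal K$ of unit vectors, and smooth positive functions $\Gamma_e$ such that $M=\sum_{e\in\mathcal K}\Gamma_e(M)^2e\otimes e$ for all symmetric matrices with $|M-\Id|<r_0$.

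\begin{proof}
Let $\mathscr A$ be the class of smooth functions on $(0,\infty)\times\R^n$ which, together with all their derivatives, extend continuously to $(0,\infty]\times\R^n$. Their time derivatives vanish at $t=\infty$. The heat flow $e^{t\Delta}u_0$ belongs to $\mathscr A\cap C([0,\infty];X)$ and vanishes at $t=\infty$; it is in $W^{1,\infty}$ for each $t>0$. Put $D_k=[2^{-k},\infty]\times\{|x|\leq k\}$. For a matrix field $G$ supported in some $D_k$, define the weak norm
\[
\n G_{\rm w}=\sup_t\ \sup_{\n\Psi_{W^{2,\infty}}\leq1}\Big|\int G(t,x):\Psi(x)\,dx\Big|.
\]

\smallskip\noindent{\it Step 1. A single wave.}
Let $b\in\mathscr A$ be supported in some $D_k$, and put $\alpha=\sup_t\n{b(t)}_{L^1\cap L^\infty}$. For $e\in\mathcal K$ and a unit vector $\xi\perp e$, set
\[
W=\mathcal D\big(\lambda^{-2}b\cos(\lambda\xi\cdot x)e\big),\qquad w=\div W,\qquad H=\partial_tW-\nabla w-(\nabla w)^\top.
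\]
Then $\div w=0$ and $\div H=(\partial_t-\Delta)w$. As $\lambda\to\infty$, we have uniformly on $D_k$
\[
|W|+|\partial_tW|=O(\lambda^{-1}),\qquad w=b\cos(\lambda\xi\cdot x)e+O(\lambda^{-1}),\qquad|\nabla w|\leq\lambda|b|+O(1).
\]
Integration by parts therefore shows that, for each fixed $v\in\mathscr A$,
\begin{equation}\label{weak}
\n H_{\rm w}+\n{v\otimes w}_{\rm w}+\n{w\otimes w-\tfrac12b^2e\otimes e}_{\rm w}\to0\qquad(\lambda\to\infty).
\end{equation}
For large $\lambda$, we also have $\n w_{L^\infty}\leq C\alpha$ and $\n{\Delta_jw}_{L^p}\leq C\alpha\min\{4^j\lambda^{-2},2^{-j}\lambda\}$, with $C$ independent of $b$. Thus
\[
2^{sj}\n{\Delta_jw}_{L^p}\leq C\alpha\lambda^s\min\{2^j/\lambda,\lambda/2^j\}.
\]
By Schur's test, any finite family of such waves with $\lambda_m\geq2\lambda_{m-1}$ satisfies
\begin{equation}\label{sum}
\sup_t\Big\|\sum_mw_m(t)\Big\|_X\leq C\Big(\sum_m(\alpha_m\lambda_m^s)^q\Big)^{1/q}.
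\end{equation}

\smallskip\noindent{\it Step 2. The iteration.}
Put $W_0=(1-e^{-t})\mathcal D\psi$, and define $w_0$ and $H_0$ from $W_0$ as above. We shall choose waves $w_1,w_2,\dots$ and set
\[
v_m=e^{t\Delta}u_0+\sum_{i=0}^mw_i,\qquad R_m=\Big(v_m\otimes v_m+\sum_{i=0}^mH_i\Big)^\circ,\qquad A_m=1+\sum_{i<m}\sup_t\n{w_i}_{W^{1,\infty}}.
\]
Let $\zeta_0=0$. For $k\geq1$, take $\zeta_k\in\mathscr A$ with $0\leq\zeta_k\leq1$, supported in $D_k$ and equal to $1$ on $D_{k-1}$. The waves are added in stages. Stage $k$ adds waves supported in $D_k$, and ends at an index $m_k$ for which
\begin{equation}\label{ind}
\n{R_{m_k}-(1-\zeta_k^2)R_0}_{\rm w}\leq2^{-k}.
\end{equation}
This holds for $k=0$ with $m_0=0$.

At stage $k\geq1$, write $R=R_{m_{k-1}}$ and choose a constant $\varrho>r_0^{-1}\max_{D_k}|R|$. For $L\in\N$, put
\[
b_e=(2\varrho/L)^{1/2}\zeta_k\Gamma_e(\Id-R/\varrho),\qquad\text{so that}\qquad\sum_{e\in\mathcal K}\big(\tfrac12b_e^2e\otimes e\big)^\circ=-\frac1L\zeta_k^2R.
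\]
We perform $L$ rounds. Each round adds, one after another, a wave with amplitude $b_e$ and direction $e$ for every $e\in\mathcal K$. There are $N=L\,\#\mathcal K$ waves in all, and each has $\alpha_m\leq C_kL^{-1/2}$ with $C_k$ independent of $L$.

First choose $L$ so large that $\alpha_m\leq2^{-k}$ and $\sum_e\sup_t\n{b_e}_{L^2}^2\leq2^{-k}$. Then choose the frequencies successively, so large that Step 1 applies, $\lambda_m\geq2\lambda_{m-1}$, and
\begin{gather}
\n{R_m-R_{m-1}-\big(\tfrac12b_e^2e\otimes e\big)^\circ}_{\rm w}\leq2^{-k-1}N^{-1},\label{c1}\\
\n{H_m}_{\rm w}\leq2^{-m},\qquad A_m^2\big(\lambda_m^{-1/2}+\lambda_m^{1/2}\sup|W_m|\big)\leq2^{-m}.\label{c2}
\end{gather}
This is possible by \eqref{weak}. We also arrange that the right side of \eqref{sum}, taken over stage $k$, is at most $4^{-k}\eps$. Under (N1) it is $O(L^{1/q-1/2})$, so a large $L$ suffices. Under (N2) we have $s<0$, so large frequencies suffice.

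Let $m$ belong to stage $k$, and let $\vartheta\in[0,1]$ be the fraction of rounds completed at $m$. By \eqref{c1} and the choice of $L$,
\[
\n{R_m-(1-\vartheta\zeta_k^2)R}_{\rm w}\leq2^{-k}.
\]
Since $R=R_0$ outside $D_{k-1}$, we have $(1-\vartheta\zeta_k^2)R=(1-\vartheta)R+\vartheta(1-\zeta_k^2)R_0$. Taking $\vartheta=1$ proves \eqref{ind}. For general $\vartheta$, it follows that $R_m$ is within $3\cdot2^{-k}$ in $\n\cdot_{\rm w}$ of a field bounded by $(1-\zeta_{k-1}^2)|R_0|$. As $R_0(t)\in L^\infty$, we conclude that
\begin{equation}\label{R0}
\lim_{m\to\infty}\int R_m(t):\nabla\PP\phi\,dx=0\qquad(0<t\leq\infty,\ \phi\in\mathscr S).
\end{equation}
By \eqref{sum}, $v_m$ converges in $C([0,\infty];X)$ to a field $u$. Stage $k$ vanishes for $t<2^{-k}$, and $\sum_{k\geq1,\,2^{-k}\leq t}4^{-k}\leq\min\{t,1\}$. So $u$ satisfies the stated estimate.

\smallskip\noindent{\it Step 3. The nonlinear term.}
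Fix $t\in(0,\infty]$, a mollifier $\chi$, and $\Psi=\nabla\PP\phi$. Constants may now depend on them. For small $\delta$, choose $m$ with $\lambda_{m+1}^{-1/2}<\delta\leq\lambda_m^{-1/2}$. By \eqref{c2},
\[
\n{u_\delta-v_{m-1}-(w_m)_\delta}_{L^\infty}\leq C\delta A_m+C\delta^{-1}\sum_{i>m}\sup|W_i|\leq C2^{-m}A_m^{-1}.
\]
Also $\n{v_{m-1}}_{W^{1,\infty}}\leq CA_m$ and $\n{(w_m)_\delta}_{L^\infty}\leq C\alpha_m\to0$. An integration by parts bounds the integrals of $v_{m-1}\otimes(w_m)_\delta$ and its transpose against $\Psi$ by $CA_m\sup|W_m|\to0$. Hence
\[
\int(u_\delta\otimes u_\delta-v_{m-1}\otimes v_{m-1}):\Psi\,dx\to0\qquad(\delta\to0).
\]
Since $\Psi$ is trace-free, \eqref{R0} shows that the nonlinear term exists in the sense of Definition \ref{df:mild}, and
\[
\langle\PP\div(u\otimes u)(t),\phi\rangle=\sum_{i\geq0}\int H_i(t):\Psi\,dx=-\sum_{i\geq0}\langle(\partial_t-\Delta)w_i(t),\phi\rangle .
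\]
By \eqref{c2}, the series converges absolutely, uniformly in $t$ and for $\phi$ in bounded subsets of $\mathscr S$. Each $w_i$ vanishes at $t=0$, so summing the Duhamel formulas for the $w_i$ gives \eqref{mild}. At $t=\infty$, the last identity is \eqref{sNS} for $u(\infty)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf}

It suffices to treat $q<\infty$. For $q=\infty$, apply the result with $q=\max\{r,3\}$ and use the embedding into $X$.

\smallskip\noindent{\it Step 1. The cases {\rm(N1)} and {\rm(N2)}.}
Fix $V_*=\div\mathcal D\psi$ with $\psi\in C_c^\infty$ and $\n{V_*}_X=1$. Let $u_m$ be given by Proposition \ref{prop:osc} with $V=4^{-m}V_*$ and $\eps=4^{-m}/8$, and put $U_m=u_m(\infty)$. Since $\min\{t,1\}\leq2(1-e^{-t})$,
\[
\tfrac34\,4^{-m}\leq\frac{\n{u_m(t)-e^{t\Delta}u_0}_X}{1-e^{-t}}\leq\tfrac54\,4^{-m},\qquad0<t\leq\infty .
\]
Thus the $u_m(t)$ are pairwise distinct for every $t>0$, and $0\neq U_m\to0$ in $X$.

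From now on we assume (N3), and take $\theta=\max\{q,4\}$ in Section \ref{sec:pre}.

\smallskip\noindent{\it Step 2. Flows near a small solution.}
We claim that the following holds for some $\eta>0$, which may be taken as small as we wish. Let $I=(t_0,t_1)$, let $w_0\in X$ be divergence-free, and suppose that
\[
\n U_{Y_{1,\infty}(I)}\leq\eta,\qquad\n{e^{(t-t_0)\Delta}w_0}_{Z_{2,\infty}(I)}\leq\eta .
\]
Then the equation
\begin{equation}\label{w}
w=e^{(t-t_0)\Delta}w_0+2\cB(U,w)+\cB(w,w)
\end{equation}
has exactly one solution with $\n w_{Z_{2,\infty}(I)}\leq4\eta$. This solution lies in $Z_{p,q}(I)\cap C(\overline I;X)$, and $w(t)\to0$ in $X$ as $t\to\infty$ if $t_1=\infty$.

To see this, use the norm $\n w_*=\n w_{Z_{2,\infty}}+\nu\n w_{Z_{p,q}}$, where $\nu>0$ is so small that $\n{e^{(t-t_0)\Delta}w_0}_*\leq2\eta$. Lemma \ref{lem:bil}, for $(p,q)$ and for $(2,\infty)$, gives
\[
\n{\cB(U,w)}_*\leq C\eta\n w_*,\qquad\n{\cB(v,w)}_*\leq C\n v_*\n w_*,
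\]
with $C$ independent of $\nu$. So the right side of \eqref{w} is a contraction on $\{\n w_*\leq4\eta\}$. The same estimates in $Z_{2,\infty}$ give uniqueness, and the last part of Lemma \ref{lem:bil} gives continuity and decay. Note that if $U$ is a mild solution, then so is $U+w$.

\smallskip\noindent{\it Step 3. A solution that becomes small.}
Let $T_1\geq0$ and let $f\in X$ be divergence-free. We show that there are $T_2\geq T_1$ and a mild solution $\tilde u\in C([T_1,\infty);X)\cap Z_{2,\theta}(T_1,\infty)$ with $\tilde u(T_1)=f$ and
\begin{equation}\label{late}
\n{e^{(t-T_2)\Delta}\tilde u(T_2)}_{Z_{2,\infty}(T_2,\infty)}\leq\eta/2.
\end{equation}
We use the splitting of Calder\'on \cite{Cal} and Gallagher--Planchon \cite{GP}. Put $f^\flat=\sum_{|j|\leq N}\Delta_jf\in L^2$. For large $N$, Step 2 with $U=0$ gives a global solution $z\in Z_{2,\theta}(T_1,\infty)$ with datum $f-f^\flat$. Consider
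\[
\partial_tv-\Delta v+\PP\div(v\otimes v+v\otimes z+z\otimes v)=0,\qquad v(T_1)=f^\flat .
\]
By \eqref{prod}, $\n{z\otimes v}_{L^2}\leq C\n z_{\dB^\sigma_{2,\theta}}\n v_{L^2}^\sigma\n{\nabla v}_{L^2}^{1-\sigma}$. Hence the Friedrichs approximations satisfy
\[
\frac d{dt}\n v_{L^2}^2+\n{\nabla v}_{L^2}^2\leq C\n z_{\dB^\sigma_{2,\theta}}^\theta\n v_{L^2}^2,
\]
and the coefficient on the right is integrable on $(T_1,\infty)$. Gronwall's inequality and the usual compactness argument give a solution $v\in L^\infty L^2\cap L^2\dot H^1$. Its three products lie in $L^2L^2$, so $v$ is continuous in $L^2$ and satisfies the Duhamel formula. By interpolation, $v\in L^\theta\dot H^\sigma\subset Z_{2,\theta}$. Thus $\tilde u=z+v$ is a mild solution in $Z_{2,\theta}(T_1,\infty)$.

Divide $(T_1,\infty)$ into finitely many intervals $I_k=(t_k,t_{k+1})$ with $\n{\tilde u}_{Z_{2,\theta}(I_k)}\leq\eta/4$. By the Duhamel formula and Lemma \ref{lem:bil},
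\[
\n{e^{(t-t_k)\Delta}\tilde u(t_k)}_{Z_{2,\infty}(I_k)}\leq\eta/4+C\eta^2\leq\eta/2.
\]
We apply Step 2 with $U=0$ on each $I_k$ in turn. Its uniqueness statement shows that $\tilde u\in C(\overline{I_k};X)$. The last interval gives \eqref{late}.

\smallskip\noindent{\it Step 4. The case {\rm(N3)}.}
Let $U_m$ be the flow of Theorem \ref{thm:per} with parameter $\eps_m$, translated in space by $10me_1$. By Theorem \ref{thm:per} (iii), we may choose $\eps_m\to0$ so small that
\[
\n{U_m}_{Y_{1,\infty}(\R)}\leq\eta,\qquad\sup_{s\in\R}\n{e^{t\Delta}U_m(s)}_{Z_{2,\infty}(0,\infty)}\leq\eta/2.
\]
Then also $\sup_t\n{U_m(t)}_X\to0$. Since $e^{t\Delta}u_0\in Z_{2,\theta}(0,\infty)$, there is $T_1>0$ with $\n{e^{t\Delta}u_0}_{Z_{2,\infty}(0,T_1)}\leq\eta/2$. We define $u_m$ in three pieces.
\begin{itemize}
\item On $[0,T_1]$, let $u_m=U_m+w$, where $w$ solves \eqref{w} with $U=U_m$ and $w_0=u_0-U_m(0)$.
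\item On $[T_1,T_2]$, let $u_m=\tilde u$, where $\tilde u$ and $T_2=T_2(m)$ come from Step 3 with $f=u_m(T_1)$.
\item On $[T_2,\infty)$, let $u_m=U_m+w$, where $w$ solves \eqref{w} with $U=U_m$ and $w_0=\tilde u(T_2)-U_m(T_2)$. This is possible by \eqref{late}.
\end{itemize}
Then $u_m\in C([0,\infty);X)$ is a mild solution with datum $u_0$, and $u_m(t)-U_m(t)\to0$ in $X$. By \eqref{Zemb}, $u_m\in L^2_{\rm loc}([0,\infty);L^2+L^\infty)$.

Fix $b\in(2,2/(1-\sigma))$. By \eqref{Zemb} and Theorem \ref{thm:per} (ii), for almost every $t\in(0,T_1)$ the points near which $u_m(t)$ fails to be in $L^b$ are exactly $10me_1+y_i(t)$, $0\leq i\leq3$. These sets are disjoint for different $m$. So no two of the $u_m$ agree on any interval $[0,T)$. \qed

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

\subsection{Uniqueness for $q=1$}
The argument is that of Meyer \cite{Mey}; its version for small stationary solutions is noted in \cite{F2}. By embedding, we may assume $p=2$. Let $u,v\in C([0,T);\dB^0_{2,1})$ be mild solutions with $u(t_0)=v(t_0)$. It suffices to show that $w=u-v$ vanishes on a short interval $I=(t_0,t_1)$.

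We have $w=\cB(f,w)$ with $f=u+v$. Write $f=f^\flat+f^\sharp$, where $f^\flat=\sum_{|j|\leq N}\Delta_jf$. By continuity, $f^\sharp\to0$ in $\dB^0_{2,1}$ as $N\to\infty$, uniformly on compact time intervals. Using \eqref{prod} for $j\leq N+5$, and the boundedness of $f^\flat$ for $j>N+5$, we get
\[
\n{\Delta_j(f\otimes w)}_{L^2}\leq\big(C2^j\|f^\sharp\|_{\dB^0_{2,1}}+C_{N,f}2^{j/2}\big)\n w_{\dB^0_{2,\infty}}.
\]
Since $\int_0^{|I|}2^je^{-c4^j\tau}d\tau\leq C2^j\min\{|I|,4^{-j}\}$, it follows that
\[
\n w_{Y_{2,\infty}(I)}\leq C\Big(\sup_I\|f^\sharp\|_{\dB^0_{2,1}}+C_{N,f}|I|^{1/4}\Big)\n w_{Y_{2,\infty}(I)}.
\]
Taking $N$ large and then $|I|$ small gives $w=0$ on $I$. \qed

\subsection{Stationary solutions in $L^2$}
On trace-free symmetric matrix fields, the operator $\cL=-(-\Delta)^{-1}\PP\div$ is convolution with
\[
k(x)S=\frac{(x\cdot Sx)\,x}{2\pi|x|^4}.
\]
Its adjoint $\cL^*$ takes values in trace-free symmetric matrices. The Hardy--Littlewood--Sobolev inequality and Plancherel's theorem give
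\begin{equation}\label{HLS}
\n{\cL^*g}_{L^4}\leq C\n g_{L^{4/3}},\qquad\n{\nabla\cL^*g}_{L^2}\leq C\n g_{L^2}.
\end{equation}
The following estimate, in the spirit of Wente's inequality \cite{Wen}, supplies the $L^\infty$ bound needed for a duality argument as in \cite{LM}.

\begin{lemm}\label{lem:wente}
Let $F\in L^1$ and $A\in L^4\cap L^\infty$ be trace-free and symmetric. If $V=\cL F\in L^2$ and $\nabla A\in L^2$, then
\[
\n{\cL^*(AV)}_{L^\infty}\leq C\big(\n{\nabla A}_{L^2}\n V_{L^2}+\n A_{L^\infty}\n F_{L^1}\big).
\]
\end{lemm}

\begin{proof}
As $AV\in L^{4/3}$, the integral defining $\cL^*(AV)$ converges absolutely almost everywhere. After a translation, we must bound $\int k(z)B\cdot A(z)V(z)\,dz$ for trace-free symmetric $B$ with $|B|\leq1$.

Let $\bar A(r)$ be the mean of $A$ on the circle $|z|=r$. Wirtinger's inequality gives $\int|A(z)-\bar A(|z|)|^2|z|^{-2}dz\leq\n{\nabla A}_{L^2}^2$. So replacing $A$ by $\bar A$ costs at most $C\n{\nabla A}_{L^2}\n V_{L^2}$. In the remaining integral we use polar coordinates and insert $V=k*F$. It is bounded by $\n A_{L^\infty}\int|F(y)|\int_0^\infty\Theta(r,y)\,dr\,dy$, where
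\[
\Theta(r,y)=\sup_{A_0,S}\Big|\int_{\mathbb S^1}k(e)B\cdot A_0\big(k(re-y)S\big)\,de\Big|
\]
and the supremum is over trace-free symmetric matrices of norm at most one. By scaling,
\[
\int_0^{2|y|}\Theta(r,y)\,dr\leq C\int_{|z|\leq2|y|}\frac{dz}{|z||z-y|}=C.
\]
For $y=0$, the integrand in $\Theta$ is a multiple of $(e\cdot Be)(e\cdot A_0e)(e\cdot Se)$, which changes sign under $e\mapsto Je$. Thus $\Theta(r,0)=0$, and the mean value theorem gives $\Theta(r,y)\leq C|y|r^{-2}$ for $r\geq2|y|$. Hence $\int_0^\infty\Theta(r,y)\,dr\leq C$.
\end{proof}

Now let $U\in L^2$ solve \eqref{sNS}, and put $F=(U\otimes U)^\circ$. The field $U-\cL F$ is harmonic and lies in $L^{2,\infty}$, so it is zero. With the mollification of Definition \ref{df:mild}, put
\[
V=U-U_\delta=\cL(F-F_\delta),\qquad\Lambda g=(\cL^*g)V.
\]
Let $\mathscr G$ be the Banach space with norm $\n g_{L^{4/3}}+\n g_{L^2}+\n{\cL^*g}_{L^\infty}$. By \eqref{HLS} and Lemma \ref{lem:wente}, the norms of $\Lambda$ on $\mathscr G$ and on $L^{4/3}$ are at most $C(\n V_{L^2}+\n{F-F_\delta}_{L^1})$. Fix $\delta$ so small that this is at most $1/2$.

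Given $\phi\in C_c^\infty$, solve $g-\Lambda g=\phi$ in $\mathscr G$ and put $A=\cL^*g$. Then $A\in L^\infty$ and $\n A_{L^4}\leq C\n\phi_{L^{4/3}}$. We have $\int V\cdot g\,dx=\int(F-F_\delta):A\,dx$. Indeed, this holds by Fubini's theorem once $V$ and $F-F_\delta$ are mollified, and we may pass to the limit because $g\in L^2$ and $A\in L^\infty$. Since $A$ is trace-free, it follows that
\[
\int V\cdot\phi\,dx=\int(U\otimes U-V\otimes V-F_\delta):A\,dx .
\]
The bracket equals $U\otimes U_\delta+U_\delta\otimes V-F_\delta$, which lies in $L^{4/3}$. Hence $|\int V\cdot\phi\,dx|\leq C\n\phi_{L^{4/3}}$, so $V\in L^4$ and $U\in L^4$. Then $F\in L^2$, and therefore $U\in H^1$. Testing \eqref{sNS} with $U$ gives $\nabla U=0$, and so $U=0$. \qed

\end{document}
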